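\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcounter{itm}[section]
\renewcommand{\theitm}{\thesection.\arabic{itm}}
\newcommand{\itm}[1]{\par\bigskip\noindent\refstepcounter{itm}{\bf\theitm\quad #1}\ }
\newcommand{\vn}{\par\medskip\noindent}
\def\B{\hfill$\square$}
\def\cA{{\cal A}}\def\cT{{\cal T}}\def\cJ{{\cal J}}\def\cO{{\cal O}}\def\cS{{\cal S}}
\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}\def\EE{{\mathbb E}}
\def\Sp{{\rm Sp}}\def\Aut{{\rm Aut}}\def\Lie{{\rm Lie}}\def\Lim{\mathop{\rm Lim}}

\begin{document}
\title{Hecke orbits of divisors in central leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
This paper is about isogenies between the members of two families of abelian varieties in characteristic $p$.

A central leaf is a locus in the moduli space on which the polarized $p$-divisible group is geometrically constant. Oort introduced these leaves in \cite{Fol} and conjectured that the Hecke orbit of a point is dense in its leaf. That is now a theorem, see \cite{Ch95}, \cite{DvH}. We take up the next question: must the Hecke orbit of a {\it divisor} in a leaf meet a given {\it curve}?

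Over the complex numbers such intersection points are found by a small perturbation. Over $\overline{\FF}_p$ this is impossible. B\'ezout's theorem does not settle the matter either. A leaf is not complete, and its boundary can absorb a positive proportion of the intersection number. For some orthogonal Shimura varieties it absorbs all of it, see \cite{JSY}.

\vn
We work over $\overline{\FF}_p$ with $p$ odd, and with principally polarized abelian varieties of dimension $g\geq 2$. Let $C$ be {\it any} non-supersingular central leaf, $D\subset C$ {\it any} prime divisor, and $\Gamma\subset C$ a curve with monodromy open in $\Sp_{2g}(\ZZ_\ell)$. The results are these.
\begin{description}
\item[\ref{main}] Infinitely many points of $\Gamma$ are isogenous to points of $D$. Unless this already holds for the generic point of $\Gamma$, the pairs related by an $\ell$-power isogeny are Zariski dense in $\Gamma\times D$, and they account for a positive proportion of the B\'ezout number.
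\item[\ref{NPcor}] For a curve with open monodromy in the stratum of a Newton polygon $\xi$, one can impose $i(\xi)+1$ equations up to isogeny at infinitely many points, provided the equations have a solution in the stratum. Here $i(\xi)$ is the dimension of the isogeny leaves.
\item[\ref{fin}] Transport the germs of $\Gamma$ through $C$ by all isomorphisms of $p$-divisible groups. The arcs on which a given non-constant function is constant lie on finitely many algebraic curves, and these come from isogenies.
\end{description}

\vn{\bf Motivation and earlier work.} A conjecture from an AIM workshop, recalled in the introduction of \cite{JSY}, predicts dense intersections for generically ordinary subvarieties of complementary dimension. Results of this kind were proved for a product of two modular curves in \cite{CO06}, for ordinary curves and special divisors in orthogonal Shimura varieties in \cite{MST}, and for ordinary curves in certain Hilbert modular surfaces in \cite{AHS}. For characteristic zero see \cite{TT}.

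Our main concern is the non-ordinary leaves. Here the closest work is by Jiang, Shankar and Yang \cite{JSY}. They treat non-ordinary curves and {\it special} divisors in orthogonal Shimura varieties, under a monodromy condition, by computing how special endomorphisms deform at supersingular points. An arbitrary divisor has no moduli interpretation, and for $g\geq3$ the Siegel space has no special divisors.

\vn{\bf Explanation of the method.} We do not compare the boundary terms with the B\'ezout number; we cancel them. Theorem \ref{fin} bounds the contact of $D$ with the translates of $\Gamma$. It follows that a non-zero polynomial in a Hecke operator kills the boundary terms. No such polynomial kills the divisor $D$. So we obtain a non-constant function $F$ on $C$ whose zeros and poles on a translate of $\Gamma$ nearly all lie on translates of $D$. A second use of \ref{fin} shows that there are many of them.

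\vn{\bf Sources of ideas.} Section 2 rests on the monodromy theorems of D'Addezio and van Hoften and on the rigidity theorem of Chai and Oort. Lemma \ref{dense} is essentially the concluding argument of \cite{DvH}. Theorem \ref{fin} is of Ax--Schanuel type; for related results on ordinary Hecke orbits see \cite{LS}. The estimate \ref{contact} is a form of the lemma on the logarithmic derivative. The function used in \ref{cusp} is of the kind used in \cite{EM}. For measures on noetherian spaces see \cite{Gi}.

\vn We do not prove the analogous statement in higher codimension, nor for small monodromy; see Section 6. The notation is collected in Section 7.

\section{Preliminaries on Hecke correspondences and on monodromy}

\itm{Definition.} {\it An irreducible variety $Y$ over an algebraically closed field, with a morphism to $\cA$, is called} big {\it if the absolute Galois group of its function field has open image in $\Sp_{2g}(\ZZ_\ell)$.}

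\itm{The correspondence $T$.}\label{T} Fix an even $e>0$ with $\ell^{e/2}\equiv1 \bmod m$. Let $\cT$ classify chains $A_0\to\cdots\to A_e$ starting at a point of $\cA$, in which each kernel is maximal isotropic in the $\ell$-torsion. The level structure is pushed forward. The two ends give finite \'etale maps $p_1,p_2:\cT\to\cA$ of degree
$$d=\prod_{i=1}^g(1+\ell^i)^e,$$
and reversing the chain exchanges them.

Thus a geometric point $y$ has $d$ {\it neighbors}, counted with multiplicity. Choosing neighbors uniformly at random gives a walk $y=y_0,y_1,y_2,\dots$. We write $\PP$ and $\EE$ for probability and expectation. The points that can be reached form the {\it orbit} of $y$. A subset $Z$ is {\it stable} if $p_1^{-1}Z=p_2^{-1}Z$. Leaves are stable.

The group $G=\Sp_{2g}(\QQ_\ell)$ acts on the tower $\cA_\infty\to\cA$ of $\ell$-power level structures. The walk comes from a bi-$\Sp_{2g}(\ZZ_\ell)$-invariant measure whose support generates $G$.

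The operator $T=p_{2*}p_1^*$ acts on cycles, and through the norm on non-zero rational functions. It multiplies degrees by $d$, because an isogeny of degree prime to $p$ identifies the Hodge bundles of semi-abelian models.

For a smooth curve $\Gamma\subset C$, the walks of length $n$ starting on $\Gamma$ form a finite \'etale cover $\Gamma_n\to\Gamma$ of degree $d^n$. The two end points give a map $\Gamma_n\to\Gamma\times C$.

\itm{Limits.}\label{lim} We write $\Lim$ for the limit in $n$ along a non-principal ultrafilter. The ultrafilter is fixed but arbitrary. We use three elementary facts.

\vn(a) {\it Limits are invariant under $n\mapsto n+1$.} The chains going back and forth along a single isogeny form an open and closed part of $\cT$ on which $p_1=p_2$. Hence an average $a_n$, over walks of length $n$, of a quantity depending on the end points is a binomial average of the corresponding averages for the rest of $\cT$. The latter will always be bounded, and then $a_{n+1}-a_n\to0$.

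\vn(b) A finite, finitely additive measure $\mu$ on the constructible subsets of a noetherian scheme is a countable sum of point masses $\mu(\eta)$. Here $\mu(\eta)$ is the infimum of the measures of the non-empty open subsets of $\overline{\{\eta\}}$. This follows by noetherian induction.

\vn(c) The walk induces a Markov chain on scheme-theoretic points. By symmetry it splits into closed irreducible {\it classes}. If a class carries a non-zero finite stationary measure, then all stationary measures on it are proportional. So if it also carries a stationary measure with all masses $\geq1$, it is finite. On $\cA$ the function $\eta\mapsto\deg\overline{\{\eta\}}$ is a stationary measure, since $T$ multiplies degrees by $d$.

\itm{Theorem}\label{chai} (Chai, \cite{Ch05}, Proposition 4.4). {\it Over an algebraically closed field of characteristic $p$, a finite class of non-supersingular points of $\cA$ consists of one point, and the closure of that point is big.} \B

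\itm{Proposition.}\label{escape} {\it Let $\Omega\supset k$ be algebraically closed, let $\Lambda$ be a finite local $\Omega$-algebra, and let $\cJ$ be the $\Omega$-scheme of $\Lambda$-valued points of $\cA$. Let $z\in\cJ(\Omega)$ lie over a non-supersingular point. If a closed subset $Z\subset\cJ$ does not contain the orbit of $z$, then $\PP(z_n\in Z)\to0$.}

\vn{\bf Proof.} Since the maps involved are \'etale, $\cT$ induces a correspondence on $\cJ$, and $G$ acts on $\cJ\times_\cA\cA_\infty$. Put $\mu(Y)=\Lim\PP(z_n\in Y)$ for $Y$ constructible. This is a stationary sum of point masses. Suppose $\mu(\eta)>0$. Then $\overline{\{\eta\}}$ meets the orbit of $z$, so $\eta$ is not supersingular.

By \ref{lim}(c) the image of $\eta$ in $\cA_\Omega$ has a finite class. By \ref{chai} its monodromy is open. Hence so is the monodromy of $\eta$. Thus a point of $\cJ\times_\cA\cA_\infty$ above $\eta$ has an open stabilizer $H\subset G$. The counting measure on $H\backslash G$ gives a stationary measure on the class of $\eta$, with finite masses $\geq1$. By \ref{lim}(c) the set $H\backslash G$ is finite, and therefore $H=G$.

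So $\overline{\{\eta\}}$ is stable, and it contains the whole orbit. Hence $\eta\notin Z$. This gives $\mu(Z)=0$, for every ultrafilter. \B

\itm{Lemma.}\label{fiber} {\it Let $Y\to C$ be big. Let $Y\to S$ be a dominant morphism of $k$-varieties whose fibers have positive dimension and are quasi-finite over $C$. Then a general closed fiber has a big component. In particular a big subvariety of $C$ contains a big curve.}

\vn{\bf Proof.} Let $\Pi$ be the monodromy group of a component of the geometric generic fiber. It is normal in the monodromy group of $Y$, so it is finite or open. Suppose it is finite. On a cover of a curve in that fiber, the abelian scheme is then isogenous to a constant one (\cite{O74}, Theorem 2.1). As the curve maps to a leaf, the kernel of the isogeny is constant (\cite{Fol}, 4.9 and its proof). This contradicts quasi-finiteness. So $\Pi$ is open.

After passing to covers of $Y$ and $S$ and shrinking, we may assume that $Y$ has monodromy group $\Pi$ and geometrically irreducible generic fiber. The Frattini quotient of $\Pi$ is finite. The corresponding cover of $Y$ has geometrically irreducible generic fiber over $S$, so its general closed fiber is irreducible. Hence the general closed fiber of $Y$ has monodromy group $\Pi$.

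For the last statement take a dominant rational map to an affine space of dimension $\dim Y-1$. \B

\itm{Results on $p$-adic monodromy.}\label{mono} Let $M$ be the isocrystal of an abelian scheme with constant Newton polygon over a smooth connected $k$-variety $Y$, and let $y\in Y(k)$. Forgetting Frobenius, there are monodromy groups
$$G^\dagger(M)\supset G(M)\supset G(M^{/y}).$$
They belong to the overconvergent isocrystal, the convergent isocrystal, and its restriction to the formal completion $Y^{/y}$. We quote the following results.

\vn(a) The identity component of $G^\dagger(M)$ is semisimple. After extension of scalars it is isomorphic to that of the algebraic $\ell$-adic monodromy group \cite{DA20}.

\vn(b) $G(M)$ is the stabilizer of the slope filtration in $G^\dagger(M)$ \cite{DA23}.

\vn(c) $G(M^{/y})$ is the unipotent radical of $G(M)$ (\cite{DvH}, Section 3).

\vn So if $Y\to C$ is big, then $G(M)$ is a proper parabolic subgroup of $\Sp_{2g}$. We write $U$ for its unipotent radical and $L$ for its Levi subgroup. Their type depends only on $C$, and $G(M^{/y})=U$.

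\vn(d) Let $y\in C(k)$. Over the perfection of $C$, the isomorphisms of $X_y$ with the universal polarized $p$-divisible group form a profinite \'etale torsor under $\Aut(X_y)$, the Igusa variety (\cite{CS}, Section 4.3; \cite{vHX}). For $Y\to C$ the image of $\pi_1(Y)$ in $\Aut(X_y)$ is Zariski dense in the monodromy group of the graded isocrystal (\cite{Crew}, \cite{vHX}). If $Y$ is big, that group is $L$.

\vn(e) Let $N\subset\Aut(X_y)$ be a closed subgroup, no open subgroup of which acts trivially on a non-zero subquotient of $\Lie\,U$. Let $Z\subset C^{/y}$ be a reduced irreducible closed formal subscheme stable under $N$. By the rigidity theorem of Chai and Oort, $Z$ is the Tate-linear formal subvariety attached to a Frobenius-stable Lie subalgebra of $\Lie\,U$. This subalgebra contains the Lie algebra of the monodromy group of $M|_Z$. See \cite{DvH}, Sections 6 and 7. We use only this consequence, which depends only on the isogeny class of $X_y$: {\it if the monodromy group of $M|_Z$ has dimension at least $\dim U$, then $Z=C^{/y}$.}

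\section{Transport of arcs}

\itm{Construction.}\label{arc} Let $\Gamma\subset C$ be a smooth big curve. Let $I$ be the perfection of the scheme of triples $(x,y,\gamma)$, with $x\in\Gamma$, $y\in C$ and $\gamma:X_x\to X_y$ an isomorphism. By \ref{mono}(d) it is profinite \'etale over the perfection of $\Gamma\times C$. In particular $I\to\Gamma\times C$ is an integral morphism.

Let $t$ be a local \'etale coordinate on $\Gamma$, and let $(x,y,\gamma)\in I(R)$ with $R$ perfect. Let $x(s)\in\Gamma(R[[s]])$ be the deformation of $x$ with coordinate $t(x)+s$. By the Serre--Tate theorem (\cite{Ka}, 1.2.1) there is a unique deformation $y(s)$ of $y$ for which $\gamma$ lifts to $X_{x(s)}\cong X_{y(s)}$. It lies in $C$. We call $(x(s),y(s))$ the {\it arc} of $(x,y,\gamma)$.

For $f$ regular on an open subset of $C$ we write
$$f(y(s))=\sum_{i\geq0}f_i\,s^i .$$
The $f_i$ are regular functions on the corresponding open subset of $I$.

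A point of $\Gamma_n$ gives a point of $I$. By uniqueness, its arc is the germ of $\Gamma_n$.

\vn The aim of this section is:

\itm{Theorem.}\label{fin} {\it Let $f$ be a non-constant regular function on an open subset $C^0\subset C$. There are finitely many irreducible curves $W_j\subset\Gamma\times C^0$ such that the arc of a point of $I(k)$ lies on some $W_j$ whenever $f$ is constant along it. Each $W_j$ dominates $\Gamma$, and the two abelian varieties over its geometric generic point are isogenous.}

\itm{Lemma.}\label{dense} {\it Let $(x,y,\gamma)\in I(k)$. Let $N\subset\Aut(X_y)$ be a closed subgroup which is Zariski dense in $L$. Then the arcs $y(s)$ of the points $(x,y,\nu\gamma)$, $\nu\in N$, are Zariski dense in $C^{/y}$.}

\vn{\bf Proof.} Let $Z$ be an irreducible component of their closure containing one of these arcs. It is stable under an open subgroup of $N$. Open subgroups of $N$ are Zariski dense in $L$, and $L$ has no trivial constituent on $\Lie\,U$. On the arc, $M$ is isomorphic to $M|_{\Gamma^{/x}}$, which has monodromy group $U$. Now apply \ref{mono}(e). \B

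\itm{Proof of \ref{fin}.} Let $\cS\subset I|_{\Gamma\times C^0}$ be the closed subset $f_1=f_2=\cdots=0$. Its image in $\Gamma\times C^0$ is closed. We show that the components $W$ of this image are the required curves.

\vn(1) {\it The arc of a point of $\cS(k)$ lies in the image of $\cS$.} The arc is a point of $I$ over an algebraic closure of $k((s))$. By uniqueness its own arc is $(x(s+s'),y(s+s'))$, and $f$ is constant on that.

\vn(2) {\it $W$ dominates $\Gamma$, and the second projection $W\to C$ is big.} Choose a smooth closed point $w\in W$ on no other component, and a point of $\cS$ above it. By (1) its arc lies in $W^{/w}$. So $W$ dominates $\Gamma$.

Let $M_1,M_2$ be the two isocrystals on the smooth locus of $W$. They are isomorphic on the arc. Hence the semisimple algebra $\mathfrak h=\Lie\,G^\dagger(M_2)\subset\mathfrak{sp}_{2g}$ contains $\mathfrak u=\Lie\,U$. Its Killing complement $\mathfrak h^\perp$ lies in the parabolic algebra $\mathfrak u^\perp$. Therefore $[\mathfrak u,\mathfrak h^\perp]\subset\mathfrak u\cap\mathfrak h^\perp=0$. The centralizer of $\mathfrak u$ is contained in $\mathfrak u$, so $\mathfrak h^\perp=0$. Now use \ref{mono}(a).

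\vn(3) {\it $W$ is a curve.} Suppose not. By \ref{fiber} there are $x\in\Gamma(k)$ and a smooth big $Y\subset C^0$ with $\{x\}\times Y\subset W$. The closed set $\cS$ has a point above the generic point of $\{x\}\times Y$. So it contains a connected component of the profinite \'etale cover $I|_{\{x\}\times Y}$.

The fiber of this component at $y\in Y(k)$ is a coset $N\gamma$, where $N$ is the image of $\pi_1(Y)$. By \ref{mono}(d) and \ref{dense}, the function $f-f(y)$ vanishes on $C^{/y}$. This is a contradiction.

\vn(4) {\it The abelian varieties are isogenous.} By (3), the arc in (2) is all of $W^{/w}$. So $G((M_1\oplus M_2)^{/w})$ has dimension $\dim U$. If the monodromy of $W$ were open in $\Sp_{2g}\times\Sp_{2g}$, this dimension would be $2\dim U$, by \ref{mono}(a)--(c).

By Goursat's lemma the two rational Tate modules become isomorphic on a finite cover of $W$. The isomorphism is unique up to a scalar and respects the Weil pairings up to a scalar. So the Frobenius of a finite field of definition multiplies it by $\pm1$. Zarhin's theorem \cite{Za} gives an isogeny. \B

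\vn Part (i) below is the Hecke orbit theorem for the prime $\ell$. We include the short deduction in order to have it in exactly this form.

\itm{Corollary.}\label{HO} {\it {\rm(i)} The only non-empty stable closed subset of $C$ is $C$. Hence $\PP(x_n\in Z)\to0$ for all $x\in C(k)$ and all closed $Z\subsetneq C$.\\
{\rm(ii)} Let $Z\subsetneq\Gamma\times C$ be closed. The components of $\Gamma_n$ which map into $Z$ have total degree $o(d^n)$ over $\Gamma$.}

\vn{\bf Proof.} (i) Let $Z\neq C$ be a minimal non-empty stable closed subset. It is irreducible and big by \ref{chai}. So it contains a smooth big curve $\Gamma'$. The geometric generic point of $\Gamma'$ has endomorphism ring $\ZZ$, and hence an infinite orbit. So the $\Gamma'_n$ give infinitely many curves in $\Gamma'\times Z$, and by minimality their projections are dense in $Z$. This contradicts \ref{fin}, applied to a function $f\neq0$ vanishing on $Z$, defined on an affine open set meeting $Z$. The second statement follows by \ref{escape}.

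(ii) Apply (i) to a point $x$ at which the fiber of $Z$ is not $C$. \B

\section{Contact with a divisor}

\itm{Notation.}\label{hyp} Let $D\subset C$ be a prime divisor and $\Gamma\subset C$ a big curve. We shrink $\Gamma$ so that it is smooth and affine, with an \'etale coordinate $t$. Put $K=k(\Gamma)$, and let $x\in C(\overline K)$ be the generic point of $\Gamma$. In Sections 3 and 4 we assume:
$$A_x\mbox{ is not isogenous to }A_y\mbox{ for any }y\in D(\overline K).\eqno(*)$$
We write $D'$ for any finite union of components of the divisors $T^jD$. Then $(*)$ holds for $D'$ as well.

A {\it place at infinity} is one of the finitely many places of $K$ not centered on $\Gamma$. For each we fix an extension $v$ to $\overline K$. Since $m\geq3$, the variety $A_x$ has semi-abelian reduction at $v$. So the points of the orbit of $x$ are tamely ramified at $v$, and they are unramified if the reduction is good.

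\itm{Distance functions.}\label{weil} Let $y$ be a point of $\cA^*$ over a field with a real valuation $v$ trivial on $k$. Scale its coordinates to have minimal valuation $0$. For $Z\subset\cA^*$ closed, let $\lambda_Z(y)$ be the minimum of $v(\sigma(y))$ over the homogeneous forms $\sigma$ vanishing on $Z$.

Suppose finitely many forms $\sigma_j$ have no common zero on $\overline C\setminus Z$. Then $\min_jv(\sigma_j(y))\ll\lambda_Z(y)$ on $\overline C$, by the Nullstellensatz. We put
$$B=\cA^*\setminus\cA,\qquad\partial=B\cup(\overline C\setminus C).$$

\itm{Theorem.}\label{contact} {\it {\rm(i)} The intersection multiplicity of $\Gamma_n$ with $D'$ at a point of $\Gamma_n$ is bounded independently of $n$ and of the point.\\
{\rm(ii)} At a place at infinity, $\sup_n\lambda_{D'\cup\partial}(x_n)$ has finite expectation. If $A_x$ has good reduction there, then $\lambda_{D'\cup\partial}$ is bounded on the orbit of $x$.}

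\vn We first control the distance to the boundary.

\itm{Lemma.}\label{cusp} {\it At a place at infinity, $\sum_n\EE\,\lambda_B(x_n)<\infty$, and $\sup_n\lambda_\partial(x_n)$ has finite expectation. If the reduction is good, then $\lambda_\partial$ is constant on the orbit of $x$.}

\vn{\bf Proof.} Choose a projective compactification of $\cT$ to which $p_1,p_2$ extend as maps to $\cA^*$. Its boundary is $p_1^{-1}B$. Since $\partial\cap\cA$ is stable and the $p_i$ are \'etale on $\cT$, the two pull-backs of the ideal of $\partial$ agree on $\cT$. So each contains the product of the other with a power of the ideal of $p_1^{-1}B$. For neighbors $y,y'$ this gives
$$|\lambda_\partial(y')-\lambda_\partial(y)|\ll\lambda_B(y).$$
It remains to prove the first assertion. For good reduction $\lambda_B=0$ on the orbit, so assume the reduction is bad.

For $y$ in the orbit, let $X_*$ be the cocharacter lattice of the toric part of the reduction. Its rank is at most $g$. The valuations of the periods give a positive definite form $Q$ on the dual lattice. Let $q$ be the dual form on $X_*$.

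\vn(1) {\it We have $\lambda_B(y)\ll1/\min_{u\neq0}q(u)$.} Use a smooth toroidal compactification (\cite{FC}, Chapter IV). Its boundary is the inverse image of $B$. We have $Q=\sum a_iQ_i$, where the $Q_i$ generate the rays of a cone and the $a_i\geq0$ are the valuations at $y$ of the local equations of the boundary components. Thus $\lambda_B(y)\ll\sum a_i$.

There are finitely many rays up to ${\rm GL}_g(\ZZ)$. So there is a constant $\epsilon>0$ such that $Q_i\geq\epsilon u_i^2$ for some non-zero integral linear form $u_i$. If $a_i>0$, then $Q\geq a_i\epsilon u_i^2$. This means that $u_i\in X_*$ and $q(u_i)\leq1/(a_i\epsilon)$.

\vn(2) Put $r=g-\frac12$. Since $g\geq2$ we have $r>g/2\geq1$. So the sum
$$\zeta(y)=\sum_{u\in X_*\ \rm primitive}q(u)^{-r}$$
converges, and $\lambda_B\ll\zeta^{1/r}$ by (1).

Let $\varphi$ be one isogeny in a chain as in \ref{T}. Then $q'(\varphi u)=\ell\,q(u)$. For $u$ primitive, $\varphi u$ is $\ell$ times a primitive vector if $u(\mu_\ell)\subset\ker\varphi$, and it is primitive otherwise. The first case has probability $1/(1+\ell^g)$. So each isogeny multiplies the expectation of $\zeta$ by
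$$\frac{\ell^r+\ell^{g-r}}{1+\ell^g}<1 .$$
By Jensen's inequality $\EE\,\lambda_B(x_n)$ decays exponentially. \B

\itm{Proof of \ref{contact}.} Choose finitely many forms $h$ vanishing on $\partial$ such that the affine sets $C_h=\overline C\setminus\{h=0\}$ cover $C$, and such that $D'$ has an equation $f$ on each $C_h$.

The functions $f_0,f_1,\dots$ of \ref{arc} have no common zero on the affine scheme $I|_{\Gamma\times C_h}$. Indeed, otherwise there is one in $I(k)$, and its arc lies in $\Gamma\times D'$. By \ref{fin} one of the curves $W_j$ then lies in $\Gamma\times D'$, against $(*)$. So there is an identity
$$\sum_{i=0}^{b}a_if_i=1,$$
with the $a_i$ integral over $\cO(\Gamma\times C_h)$. In particular $f$ vanishes to order at most $b$ on every arc. This proves (i).

Let $y$ be in the orbit of $x$. Choose $h$ with $v(h(y))$ minimal, so that $v(h(y))\ll\lambda_\partial(y)$. An isogeny from $x$ to $y$ gives a point of $I(\overline K)$. At this point integrality gives
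$$-v(a_i)\ll1+\lambda_\partial(y).$$
At the same point $f_i$ is the $i$-th Hasse derivative of $f(y)$ with respect to $t$.

Let $z$ be a uniformizer of $K$ at $v$. By tameness $f(y)$ is a series in $z$ with exponents in $\ZZ_{(p)}$. So its $i$-th Hasse derivative with respect to $z$ has valuation at least $v(f(y))-i$. Changing the variable to $t$, we get $v(f_i)\geq v(f(y))-O(1)$ for $i\leq b$. The identity now gives
$$v(f(y))\ll1+\lambda_\partial(y).$$
Write $f=\sigma/h^a$. The form $\sigma h$ vanishes on $D'\cup\partial$. Hence $\lambda_{D'\cup\partial}(y)\ll1+\lambda_\partial(y)$, and (ii) follows from \ref{cusp}. \B

\section{Cancelling the boundary}

We keep the notation of \ref{hyp}. The result of this section is:

\itm{Theorem.}\label{cancel} {\it There is a non-constant $F\in k(C)$, with divisor supported on some $D'$, such that at every place at infinity}
$$\Lim\ \EE\,|v(F(x_n))|=0 .$$

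\vn Supersingular places and the other places are treated differently. For the latter we need a lemma.

\itm{Lemma.}\label{generic} {\it Let $K'\supset k$ be algebraically closed and complete for a real valuation $w$. Let $y\in C(K')$ have good, non-supersingular reduction. Let $\phi\in k(C)$ be a unit at $y$. Then there is a real number $a$ with $\PP(w(\phi(y_n))=a)\to1$.}

\vn{\bf Proof.} Write $\phi$ as a quotient of two forms not vanishing at $y$. It suffices to prove the statement for one such form $\sigma$.

Lift the residue field $\Omega$ of $K'$ to the valuation ring. Let $R$ be the image, under $y$, of the completed local ring of $\cA_\Omega$ at the reduction of $y$. It is a complete noetherian local ring with residue field $\Omega$. Since $\cT$ is finite \'etale over $\cA$, the orbit of $y$ lies in $\cA(R)$.

Each ideal $\{w>a\}$ of $R$ has finite colength. So $w$ takes only finitely many values on $R$ below any bound. Hence $w(\sigma)$ attains a minimum $a$ on the orbit. Apply \ref{escape} with $\Lambda=R/\{w>a\}$ and with $Z$ the locus where $\sigma$ vanishes in $\Lambda$. \B

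\itm{Proof of \ref{cancel}.}
\vn(1) {\it A first function.} The divisors $T^jD$ are all defined over one finite field. The Picard group of a smooth variety over a finite field is finitely generated (\cite{La}, Chapter 2, Section 7). So there are a non-zero polynomial $P_0$ over $\ZZ$ and a function $F_0$ with ${\rm div}(F_0)=P_0(T)D$.

By \ref{HO}(i) the class of the generic point of $D$ is infinite. So each $T^jD$ has a component which occurs in no $T^iD$ with $i<j$. It follows that {\it $P(T)F_0$ is non-constant for every non-zero polynomial $P$ over $\ZZ$.} Here polynomials in $T$ act multiplicatively on functions.

Let $\phi$ be any function with divisor supported on some $D'$. There are finitely many expressions $\phi=\sigma_j/\sigma_j'$ such that the forms $\sigma_j\sigma_j'$ have no common zero on $C\setminus D'$. By \ref{weil},
$$|v(\phi(y))|\ \leq\ \min_jv(\sigma_j\sigma_j'(y))\ \ll\ \lambda_{D'\cup\partial}(y).\eqno(**)$$

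\vn(2) {\it Places with good supersingular reduction.} Here the orbit of $x$ lies in $\cA(k[[z]])$. By $(**)$ and \ref{contact}(ii) there is an integer $b$ such that, on the orbit, $v(F_0(y))$ depends only on $y \bmod z^b$.

The image $\Sigma_v$ of the orbit in $\cA(k[z]/z^b)$ is finite. Indeed, the reductions $\bar y$ lie in a finite set, because supersingular leaves have dimension zero. Given $\bar y$, the point $y$ is determined by an isomorphism $X_{\bar x}\to X_{\bar y}$, by Serre--Tate. Its class modulo $z^b$ is unchanged if we compose with an automorphism of $X_{\bar x}$ that lifts to $X_x \bmod z^b$. These automorphisms form an open subgroup (\cite{Ka}, 1.1.3).

Let $P_v$ be the characteristic polynomial of $T$ on the functions on $\Sigma_v$. For every multiple $P$ of $P_v$, the function $P(T)F_0$ has valuation $0$ on the whole orbit. We define
$$F=(T-d)\prod_vP_v(T)\cdot F_0,$$
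the product taken over the places at infinity with good supersingular reduction. It is non-constant by (1), and it satisfies the theorem at these places.

\vn(3) {\it The other places.} Choose $D'$ containing the supports of the divisors of $F_0$ and $F$. Consider the Berkovich space of $\overline C$ over the trivially valued field $k$. It is compact, and the $\lambda_Z$ are continuous functions on it with values in $[0,\infty]$. Let $\mu$ be the weak limit, along the ultrafilter, of the laws of the points $(x_n,v)$. The following hold $\mu$-almost everywhere:
\begin{itemize}
\item $\lambda_{D'\cup\partial}<\infty$, by \ref{contact}(ii);
\item $\lambda_B=0$, by \ref{cusp};
\item $\lambda_Z=0$ for $Z$ the supersingular locus, because this locus is closed in $\cA^*$ and no $x_n$ reduces into it.
\end{itemize}
So almost every point lies over $C\setminus D'$ and has good, non-supersingular reduction. This is so even if $A_x$ has bad reduction at $v$.

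Averaging over neighbors preserves the continuous functions with compact support on the Berkovich space of $C$, since the $p_i$ are finite \'etale. So $\mu$ is stationary by \ref{lim}(a). Start the walk at a point $y_0$ with law $\mu$. The probability that
$$v(F_0(y_j))\neq v(F_0(y_{j+1}))$$
is independent of $j$. By \ref{generic} and dominated convergence it tends to $0$. So it is $0$. Thus $v(F_0)$ is constant on the orbit of almost every point. Because of the factor $T-d$, we get $v(F)=0$ almost everywhere.

The function $v(F)$ is continuous over $C\setminus D'$. By $(**)$ and \ref{contact}(ii) the variables $v(F(x_n))$ are uniformly integrable. Hence
$$\Lim\ \EE\,|v(F(x_n))|=\int|v(F)|\,d\mu=0.\eqno\square$$

\section{Curves meet the Hecke orbit of a divisor}

\itm{Theorem.}\label{main} {\it Let $C$ be a non-supersingular central leaf, $D\subset C$ a closed irreducible subvariety of codimension one, and $\Gamma\subset C$ a big curve.\\
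{\rm(i)} Infinitely many points of $\Gamma(k)$ are isogenous to points of $D(k)$.\\
{\rm(ii)} Assume $(*)$. Let $N_n$ be the number of walks $y_0,\dots,y_n$ with $y_0\in\Gamma(k)$ and $y_n\in D(k)$. Then
$$0<\liminf_n\frac{N_n}{d^n}\leq\limsup_n\frac{N_n}{d^n}<\infty .$$
For every closed $Z\subsetneq\Gamma\times D$, only $o(d^n)$ of these walks have $(y_0,y_n)\in Z$. In particular the pairs related by an $\ell$-power isogeny are Zariski dense in $\Gamma\times D$.}

\vn Here walks are counted as chains of isogenies.

If $(*)$ fails, then (i) follows by spreading out an isogeny. So assume $(*)$; it then suffices to prove (ii). By \ref{HO}(i), finitely many starting points contribute $o(d^n)$ walks. So we may shrink $\Gamma$ as in \ref{hyp}.

For a constructible set $Z$ contained in some $\Gamma\times D'$ put
$$\nu(Z)=\Lim\ d^{-n}\,\#\{\mbox{points of $\Gamma_n(k)$ mapping into }Z\}.$$
A component of $\Gamma_n$ of degree $\delta$ over $\Gamma$ has degree $\delta\deg\Gamma$ for each of its two maps to $\cA^*$. It does not map into $D'$. So by B\'ezout it has $O(\delta)$ points in $D'$. This gives the upper bound in (ii), and it shows that $\nu(Z)$ is finite. By \ref{lim}, $\nu$ is a sum of point masses, stationary for the walk in the second factor of $\Gamma\times C$.

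\itm{Lemma.}\label{atoms} {\it The measure $\nu$ has no mass at points of codimension $\geq2$ in $\Gamma\times C$.}

\vn{\bf Proof.} Use the Segre embedding, and consider a class of such points. They have a common dimension $w\leq c-1$, where $c=\dim C$. Both $\nu$ and the degree are stationary measures on the class. So the value of $\rho=\nu/\deg$ at a point is an average, with positive weights, of its values at the neighbors.

Fix $\epsilon>0$. Take finitely many points of the class with $\rho\geq\epsilon$, of total degree $\Delta$. In degree $a$, the union of their closures has Hilbert function at most $\Delta\binom{a+w}{w}$, see \cite{Cha}. The Hilbert function of $\Gamma\times C$ is at least $\binom{a+c+1}{c+1}$. So these points lie on a hypersurface of degree $O(\sqrt\Delta)$ which does not contain $\Gamma\times C$.

By \ref{HO}(ii) the components of $\Gamma_n$ inside this hypersurface contribute nothing to $\nu$. The other components meet it in $O(\sqrt\Delta\,d^n)$ points. Hence $\epsilon\Delta\ll\sqrt\Delta$. So only finitely many points of the class have $\rho\geq\epsilon$.

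If $\rho\neq0$, it therefore attains its maximum. By the averaging property it is constant, and the class is finite. A non-empty fiber over $\Gamma(k)$ of the closure of the class is then a stable closed subset of some $D'$. This contradicts \ref{HO}(i). \B

\vn For $\phi\in k(C)$ let $\deg_n\phi$ be the sum of the degrees of $\phi$ on the smooth completions of those components of $\Gamma_n$ on which it is generically regular. A component of degree $\delta$ over $\Gamma$ contributes $O(\delta)$. Put
$${\rm ht}(\phi)=\Lim\ d^{-n}\deg_n\phi .$$
By \ref{HO}(ii), in this limit we may ignore the components mapping into any fixed proper closed subset of $C$.

\itm{Lemma.}\label{height} {\it If $F\in k(C)$ is non-constant, then ${\rm ht}(F)>0$.}

\vn{\bf Proof.} The functions of height $0$ form a subfield $E$ of $k(C)$. The pole divisor of a root of a monic polynomial is at most the sum of the pole divisors of its coefficients. So $E$ is algebraically closed in $k(C)$. The heights of the affine coordinates on $C$ add up to at least $\deg\Gamma$. Hence $E$ has transcendence degree $b<c$.

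Suppose $F\in E$. Let $\cT_j\to C$ be the finite \'etale cover of walks of length $j$. The poles of an elementary symmetric function $\phi$ of the $d^j$ values $F(y_j)$ are bounded by the norm of the poles of $F$. So $\deg_n\phi\leq\deg_{n+j}F+o(d^n)$. By \ref{lim}(a) we get $\phi\in E$. Thus the function $F(y_j)$ on $\cT_j$ is algebraic over $E$, for every $j$.

A transcendence basis of $E$ gives a flat morphism $\pi:C^0\to{\mathbb A}^b$ on a dense open subset of $C$. On the open part of $\cT_j|_{C^0}$ where $F(y_j)$ is regular, the map $(\pi(y_0),F(y_j))$ has image of dimension $b$. So all components of its fibers have dimension at least $c-b$. That is the dimension of the fibers of $\pi(y_0)$. Hence $F(y_j)$ is constant on the components of the latter.

By \ref{fiber} some fiber of $\pi$ contains a smooth big curve $\Gamma'$. We have shown that $F$ is constant on every component of every $\Gamma'_j$ on which it is generically regular. By \ref{HO}(i) these components are dense in $\Gamma'\times C$. This contradicts \ref{fin} for the curve $\Gamma'$. \B

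\itm{Proof of \ref{main}.} By \ref{atoms} we have $\nu(Z)=0$ for all closed $Z\subsetneq\Gamma\times D$. Suppose that also $\nu(\Gamma\times D)=0$. By stationarity $\nu$ then vanishes on the class of the generic point of $\Gamma\times D$. By \ref{atoms} we get $\nu(\Gamma\times D')=0$ for every $D'$.

Take $F$ as in \ref{cancel}, and count its zeros and poles on the completion of $\Gamma_n$. Those on $\Gamma_n$ lie over $D'$, and their multiplicities are bounded by \ref{contact}(i). Those above a place $v$ at infinity have total multiplicity $d^n\,\EE\,|v(F(x_n))|$. Hence
$${\rm ht}(F)\ \ll\ \nu(\Gamma\times D')+\sum_v\Lim\ \EE\,|v(F(x_n))|\ =\ 0 .$$
This contradicts \ref{height}. So $\nu(\Gamma\times D)>0$. Since the ultrafilter was arbitrary, (ii) follows. \B

\vn Oort's product structure carries the theorem from a leaf to a whole Newton polygon stratum.

\itm{Corollary.}\label{NPcor} {\it Let $W\subset\cA$ be the open stratum of a non-supersingular Newton polygon $\xi$, and let $\Gamma\subset W$ be a big curve. Let $Y\subset W$ be closed and non-empty. Assume one of the following.\\
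{\rm(a)} $\dim Y\geq c(\xi)-1$, and $Y$ meets every isogeny leaf in a finite set.\\
{\rm(b)} $Y$ is the common zero locus in $W$ of $i(\xi)+1$ Siegel modular forms of positive weight.\\
Then infinitely many points of $\Gamma(k)$ are isogenous to points of $Y(k)$.}

\vn{\bf Proof.} By \cite{Fol}, 5.3 and its proof, there is a finite surjection $\Phi:S\times J\to W$. Here $J$ is complete of dimension $i(\xi)$, each $\Phi(S\times\{u\})$ is a central leaf, and each $\Phi(\{s\}\times J)$ is an isogeny leaf. The abelian scheme on $S\times J$ is isogenous to one pulled back from $S$.

Fix $u_0\in J(k)$ and put $\psi(s,u)=\Phi(s,u_0)$. This is a proper map onto a leaf $C$. A component of $\Phi^{-1}\Gamma$ dominating $\Gamma$ maps under $\psi$ onto a big curve.

The closed set $\psi(\Phi^{-1}Y)$ has codimension at most one in $C$. In case (a) this holds because $\psi$ is quasi-finite on $\Phi^{-1}Y$. In case (b) the image of $\Phi^{-1}Y$ in $S$ is non-empty, and it is the zero locus of the resultant of the forms along $J$. Apply \ref{main}(i) to a prime divisor contained in $\psi(\Phi^{-1}Y)$. \B

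\section{Some questions}

\itm{Question.} {\it Let $Y,Y'\subset C$ be subvarieties with $\dim Y+\dim Y'\geq\dim C$, and let $Y$ be big. Are the isogenous pairs dense in $Y\times Y'$?} Our argument does not reach this. In \ref{cancel} a relation in the Picard group produces a function, and we know no substitute for that step in higher codimension.

\itm{Question.} {\it For which curves of smaller monodromy does \ref{main} hold?} The examples in \cite{JSY} show that some condition is needed for orthogonal Shimura varieties. The assumption $p>2$ enters only through the results quoted from \cite{DvH} and \cite{Za}.

\itm{Remark.} We used no description of the boundary of $C$. In \cite{Fol}, 6.10 it is asked whether every leaf has the same boundary as the central stream of its Newton polygon. The answer is no for $g\geq4$.

Let $A$ be principally polarized and supersingular of dimension $g-1$, with $a(A)=1$; see \cite{LO}. Its products with ordinary elliptic curves lie in one leaf. The boundary of that leaf contains the product of $A$ with a supersingular elliptic curve, which has $a$-number $2$. On the closure of the central stream with the same Newton polygon, the $a$-number is at least $g-1$.

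\section{Notations}

\itm{} The prime $p$ is odd, $k=\overline{\FF}_p$, and $g\geq2$. We fix a prime $\ell\neq p$ and an integer $m\geq3$ prime to $p\ell$. We write $\cA$ for the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level-$m$-structure. For a point $y$ we write $A_y$ for the abelian variety, and $X_y$ for its $p$-divisible group with its quasi-polarization. Isomorphisms $X_x\to X_y$ respect quasi-polarizations. Two points are called isogenous if their abelian varieties are.

\itm{} The minimal compactification $\cA^*$ is embedded in a projective space by a power of the Hodge line bundle. The degree of a subvariety of $\cA$ is the degree of its closure. Curves are irreducible and locally closed. Constants implied by $\ll$ and $O(\cdot)$ do not depend on $n$ or on the point in the orbit.

\itm{} The letter $C$ denotes a non-supersingular central leaf, and $\overline C$ its closure in $\cA^*$. It is smooth by \cite{Fol}, 3.13. Non-supersingular leaves and Newton polygon strata are irreducible by \cite{CO11}. As in \cite{Fol}, $c(\xi)$ and $i(\xi)$ are the dimensions of the central leaves and of the isogeny leaves with Newton polygon $\xi$.

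\end{document}
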